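\documentclass[11pt]{article}
\usepackage[left=1.2in,right=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Main}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
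\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Near equality in Young's inequality and Gromov's theorem\\ for discrete quantum groups and tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove Gromov's polynomial growth theorem for discrete quantum groups and, more generally, for rigid C$^*$-tensor categories. Up to Morita equivalence and finite index, a finitely generated category of polynomial growth is the product of the dual of a compact Lie group and a nilpotent group twisted by a $3$-cocycle. These are exactly the categories on which the convolution powers of a random walk attain Young's inequality up to a constant.
\end{abstract}

\section{INTRODUCTION}
One of the oldest estimates of harmonic analysis on groups is the convolution inequality of Young \cite{Young}. Let $\Gamma$ be a group with a finite symmetric generating set containing the identity. Let $V(n)$ be the size of the ball of radius $n$, and $h_n$ the $n$-th convolution power of the uniform probability on the generating set. Young's inequality gives
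$$\|h_n*h_n\|_2\leq\|h_n\|_1\|h_n\|_2 .$$
It becomes an equality if $h_n$ is replaced by the indicator function of a finite subgroup. This suggests two questions:
\begin{itemize}
\item[1.] When is the inequality attained up to a constant independent of $n$?
\item[2.] How do $V(n)$ and $\|h_n\|_2$ behave in that case?
\end{itemize}
The first question is answered by theorems of Varopoulos (see \cite{VSC}) and Gromov \cite{Gromov}. It happens exactly when $V$ is polynomially bounded, and this happens exactly when $\Gamma$ has a nilpotent subgroup of finite index. As to the second, Bass \cite{Bass} and Guivarc'h \cite{Guiv} showed that $V(n)\asymp n^D$ for an integer $D$, and then $\|h_n\|_2^2\asymp n^{-D/2}$ by \cite{VSC}.

Young's inequality is now available for quantum symmetries. It was proved for subfactors by Jiang, Liu and Wu \cite{JLW}. Liu, Wang and Wu \cite{LWW} proved it for locally compact quantum groups and showed that group-like projections give equality. Extremizers and best constants are studied further in \cite{JLW2,WY1,WY2}. Growth of discrete quantum groups was studied by Banica and Vergnioux \cite{BV}. They asked for the quantum version of the relation between volume growth and random walks, and they showed that the dual of a simply connected compact Lie group $K$ grows like $n^{\dim K}$. D'Andrea, Pinzari and Rossi \cite{DPR} treated the duals of all compact groups. So there are two classical sources of polynomial growth: nilpotent groups and duals of compact Lie groups.

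The purpose of this paper is to show that there is essentially no other source. We work with a rigid C$^*$-tensor category $\cC$, a setting which covers both discrete quantum groups and finite index subfactors. For a generator $u$, the volume $V(n)$ is the sum of $d(x)^2$ over the simple objects $x$ of $u^{\ot n}$, and $h_n$ is the density of the random walk given by tensoring with $u$.

\begin{main}[Theorems \ref{gromov} and \ref{young}]
Let $\cC$ be a finitely generated rigid C$^*$-tensor category with simple unit. The following are equivalent.
\begin{itemize}
\item[(1)] There is $c>0$ such that $\|h_n*h_n\|_2\geq c\|h_n\|_1\|h_n\|_2$ for all $n$.
\item[(2)] There is $k$ such that $V(n)\leq n^k$ for infinitely many $n$.
\item[(3)] Some category Morita equivalent to $\cC$ has a subcategory of finite index equivalent to
$$\Rep K\boxtimes\Hilb_\Gamma^\omega,$$
where $K$ is a compact connected Lie group with trivial center, $\Gamma$ is a finitely generated torsion-free nilpotent group, and $\omega\in Z^3(\Gamma,\mathbb{T})$.
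\end{itemize}
In this case $V(n)\asymp n^D$ and $\|h_n\|_2^2\asymp n^{-D/2}$, where the integer $D$ is the sum of $\dim K$ and the growth degree of $\Gamma$.
\end{main}
The terminology is explained in Section 2. No braiding and no commutativity of the fusion rules is assumed. For quantum groups the result reads as follows.

\begin{main}[Corollary \ref{qg}]
Let $\mathbb{G}$ be a finitely generated discrete quantum group whose balls have polynomially bounded Haar weight. Then the representation category of its compact dual is as in (3), and the Haar weight of the ball of radius $n$ is comparable to $n^D$ for an integer $D$. In particular, the Hopf algebra of a compact matrix quantum group of Kac type has integer or infinite Gelfand--Kirillov dimension.
\end{main}

We also determine the categories with a recurrent random walk, and we show that $\Rep K$, for $K$ as in (3), is determined by its fusion rules and dimensions. Volumes are always measured with quantum dimensions. The duals of the $q$-deformations $K_q$ have exponential growth in this sense, so our results say nothing about them.

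The proof uses Gromov's theorem for groups. Its analytic part adapts Ozawa's proof \cite{Ozawa} of that theorem, which builds on \cite{Shalom,Kleiner,EK}, to the representation theory and cohomology of tensor categories developed in \cite{NY,PSV}. This produces a finite-dimensional object of the Drinfeld center with nonzero first cohomology. For a group, such an object gives a linear representation. In a category there is no classical group in sight. The main new observation is that nonzero cohomology forces the braiding of the object to be a symmetry. The Doplicher--Roberts theorem then supplies a compact Lie group, and the cocycle either enlarges a grading group of the category or splits off a factor $\Rep G$.

The paper is arranged in the following way. Section 2 collects facts on growth, gradings and centers. Section 3 constructs harmonic cocycles. Section 4 extracts compact groups from them. Section 5 proves the structure theorem, and Section 6 returns to Young's inequality.

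\section{PRELIMINARIES}
Throughout, a \emph{category} is a strict rigid C$^*$-tensor category with simple unit $\one$, closed under finite direct sums and subobjects; see \cite{NT}. A \emph{subcategory} is full and closed under tensor products, conjugates, direct sums and subobjects. A category is \emph{finite} if the set $\Irr\cC$ of classes of simple objects is finite. The categories whose simple objects are all invertible are the categories $\Hilb_\Gamma^\omega$ of $\Gamma$-graded finite-dimensional Hilbert spaces with associator $\omega$.

We write $XY$ for $X\ot Y$, we write $X\subset Y$ if $X$ embeds in $Y$, and we put $N_{XY}^z=\dim\Hom(z,XY)$. Standard solutions $R_X:\one\to\bar XX$ and $\bar R_X:\one\to X\bar X$ of the conjugate equations give the dimension $d(X)$, the spherical trace $\Tr_X$, the normalized trace $\tr_X=\Tr_X/d(X)$, and the partial traces $\iota\ot\Tr_X$. Since $d(x)\geq1$ for simple $x$, we have $\|a\|\leq\Tr(a)$ for every positive morphism $a$.

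Give $x\in\Irr\cC$ the mass $d(x)^2$. All norms $\|\cdot\|_p$ of functions on $\Irr\cC$ refer to this measure. The convolution is
$$(f*g)(z)=\frac1{d(z)}\sum_{x,y}N_{xy}^z\,d(x)d(y)f(x)g(y).$$
By Frobenius reciprocity, $P_xg=d(x)^{-2}1_x*g$ defines a Markov operator preserving the measure, and the same holds for convolution on the right. Hence Young's inequality holds in the form
\begin{equation}\label{Y}
\|f*g\|_p\leq\|f\|_1\|g\|_p,\qquad \|f*g\|_p\leq\|f\|_p\|g\|_1 .
\end{equation}
Let $|X|$ be the measure of the set of simple subobjects of $X$. For $Y\neq0$,
\begin{equation}\label{sumset}
|X|\leq|XY|\leq d(Y)^2|X|,
\end{equation}
and likewise for $YX$. The upper bound holds because $|xY|\leq d(xY)^2$. For the lower bound, let $F$ be the set of simple subobjects of $X$ and let $y\subset Y$ be simple. Then $\|1_F*1_y\|_1=|X|d(y)^2$, while $\|1_F*1_y\|_\infty\leq d(y)^2$ by (\ref{Y}).

A \emph{generator} is an object $u\cong\bar u$ containing $\one$ such that every simple object lies in some power $u^n$. We put
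$$V(n)=|u^n|,\qquad h_n(x)=\frac{\dim\Hom(x,u^n)}{d(x)d(u)^n},\qquad D(\cC)=\liminf_{n\to\infty}\frac{\log V(n)}{\log n}.$$
The number $D(\cC)$ does not depend on $u$, and it does not increase on passing to a finitely generated subcategory. We have $h_n*h_m=h_{n+m}$ and $\|h_n\|_1=1$. The operator $Pf=h_1*f$ is given by
\begin{equation}\label{kappa}
d(x)^2(Pf)(x)=\sum_y\kappa(x,y)f(y),\qquad \kappa(x,y)=\frac{d(x)d(y)N_{uy}^x}{d(u)} .
\end{equation}
The kernel $\kappa$ is symmetric and $\sum_y\kappa(x,y)=d(x)^2$. So $P$ is a self-adjoint contraction on $\ell^2$, and $1+P\geq2/d(u)$ because $\one\subset u$.

A subcategory $\cC_0\subset\cC$ has \emph{finite index} if there is $T\in\cC$ such that every simple object of $\cC$ lies in $YT$ for some $Y\in\cC_0$. A category is \emph{Morita equivalent} to $\cC$ if it is equivalent to the category ${}_Q\cC_Q$ of bimodules over a connected Q-system $Q\in\cC$. Equivalently, the two categories are the corners of a rigid C$^*$-2-category with two objects joined by a nonzero 1-morphism \cite{Mu03,NY}.

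\begin{definition}
A reduction of $\cC$ is a category equivalent to a finite index subcategory of a category Morita equivalent to $\cC$.
\end{definition}

\begin{lemma}\label{reduction}
A reduction of a reduction of $\cC$ is a reduction of $\cC$. If $\cC$ is finitely generated, so is each reduction $\cC'$, and $V'(n)\leq CV(Cn)$ and $V(n)\leq CV'(Cn)$ for some integer $C$. In particular $D(\cC')=D(\cC)$.
\end{lemma}
\begin{proof}
Morita equivalence and finite index are both transitive. Suppose $\cC_0\subset\cC$ has finite index, witnessed by $T\supset\one$, and $Q\in\cC_0$. Every $Q$-bimodule $X$ lies in $QXQ$, hence in $(QYQ)\ot_Q(QTQ)$ for some $Y\in\cC_0$. So ${}_Q(\cC_0)_Q$ has finite index in ${}_Q\cC_Q$, which proves the first claim.

Choose $Y\in\cC_0$ with $Tu\subset YT$. Then $u^n\subset Y^nT$. A simple object of $\cC_0$ contained in $Y^nT$ lies in $Y^nT_0$, where $T_0$ is the largest subobject of $T$ in $\cC_0$. Thus $Y$ and $T_0$ generate $\cC_0$, and (\ref{sumset}) gives the volume estimates for $\cC_0$.

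Finally, let $M$ be a nonzero 1-morphism of a Morita equivalence, and choose $u\supset M\bar M$. Then $u'=\bar MuM$ satisfies $\bar Mu^nM\subset u'^n\subset\bar Mu^{2n}M$. Since $X'\subset\bar M(MX'\bar M)M$ for all $X'$, the object $u'$ is a generator, and $V'(n)\leq d(M)^4V(2n)$. The other estimate follows by symmetry.
\end{proof}

A \emph{grading} of $\cC$ with values in a group is a map $\gamma$ on $\Irr\cC$ such that $\gamma(z)=\gamma(x)\gamma(y)$ whenever $z\subset xy$. Its image $U$ is a group, and we say that $\cC$ is \emph{graded by} $U$. We write $\cC_g$ for the objects of degree $g$ and call $\cC_e$ the \emph{kernel}. The preimage of a subgroup of finite index is a subcategory of finite index.

By Gromov's theorem in the form of \cite{DW}, a finitely generated group with $D<\infty$ has a torsion-free nilpotent subgroup of finite index. Its Hirsch length $\ell$ is at most $D$ \cite{Bass,Guiv}. We recall that $\ell$ is additive in extensions of such groups and vanishes only for finite groups. The next lemma follows an argument of Milnor \cite{Milnor}.

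\begin{lemma}\label{kernel}
Let $\cC$ be finitely generated with $D(\cC)<\infty$, and graded by $U$. Then $U$ is finitely generated and virtually nilpotent, $\ell(U)\leq D(\cC)$, and the kernel is finitely generated.
\end{lemma}
\begin{proof}
The ball of radius $n$ in $U$ has at most $V(n)$ elements, which gives the claims on $U$. The group $U$ has a finite subnormal series with finite or infinite cyclic factors. By Lemma \ref{reduction} it remains to treat $U=\mathbb{Z}$.

Let $t$ be simple of degree one, and write $t^{-k}=\bar t^{\,k}$. Since $x\subset(xt^{-k})t^k$, the category is generated by $t$ and a self-conjugate object $a\supset\one$ of degree zero. Put $a_k=t^kat^{-k}$. In a word of degree zero in $a,t,\bar t$, insert $\one\subset t^{-k}t^k$ after each initial segment of degree $k$. This shows that the $a_k$, $k\in\mathbb{Z}$, generate the kernel.

Let $\cN_m$ be generated by $a_0,\dots,a_m$. Suppose that for every $m$ some simple $y\subset a_{m+1}$ is not in $\cN_m$. The objects $a_0\cdots a_m$ and $a_0\cdots a_my$ then have no common simple subobject. So (\ref{sumset}) gives $|a_0\cdots a_{m+1}|\geq2|a_0\cdots a_m|$. Hence $V(Cm^2)\geq2^m$ for all $m$, contradicting $D(\cC)<\infty$.

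Thus $a_{m+1}\in\cN_m$ for some $m$. As $tXY\bar t\subset(tX\bar t)(tY\bar t)$, we get $t\cN_m\bar t\subset\cN_m$, so $a_k\in\cN_m$ for all $k\geq0$. Negative $k$ are handled in the same way.
\end{proof}

A grading $\delta$ with values in $(\mathbb{C},+)$ is called \emph{additive}. It is the same as a natural family $\delta_X\in\End(X)$ with $\delta_{XY}=\delta_X\ot1+1\ot\delta_Y$.

\begin{lemma}\label{enlarge}
Let $\cC$ be graded by $U$ with kernel $\cN$. If $\cN$ has a nonzero additive grading $\delta$, then $\cC$ is graded by a group which maps onto $U$ with infinite kernel.
\end{lemma}
\begin{proof}
We use the universal grading of \cite{GN}. Let $\cA\subset\cN$ be generated by the objects $x\bar x$, $x\in\Irr\cC$. If $x,y,z,z'$ are simple and $z,z'\subset xy$, then $z'\subset x\bar xz$, so $z'\bar z\in\cA$. Hence $xy\bar y\bar x\in\cA$, and therefore $x\cA\bar x\subset\cA$. It follows that $x\bar y\in\cA$ defines an equivalence relation on $\Irr\cC$ whose classes form a grading group $\tilde U$ with kernel $\cA$. This group maps onto $U$.

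Let $x\in\Irr\cC$, $A=x\bar x$, and $m=1\ot R_x^*\ot1:AA\to A$. Since $A\in\cN$,
$$d(x)\delta_A=m\,\delta_{AA}\,m^*=m(\delta_A\ot1)m^*+m(1\ot\delta_A)m^* .$$
The first term on the right is $(\iota\ot\Tr_{\bar x})(\delta_A)\ot1_{\bar x}$, a scalar because $x$ is simple. The second is a scalar for the same reason. So $\delta_A$ is a scalar, and it is zero as $\one\subset A$. Thus $\delta$ vanishes on $\cA$ and defines a nonzero homomorphism from the kernel of $\tilde U\to U$ to $\mathbb{C}$.
\end{proof}

The \emph{Drinfeld center} $\cZ(\cC)$ consists of the objects $E\in\cC$ with a half-braiding. This is a natural family of isomorphisms $c^E_X:XE\to EX$ with $c^E_{XY}=(c^E_X\ot1)(1\ot c^E_Y)$. We do not require them to be unitary. The center is an abelian braided pivotal category, with a natural twist $\theta_E=(\iota\ot\Tr_E)(c^E_E)$. The \emph{unitary} objects, those with unitary half-braidings, form a full semisimple subcategory, which is a rigid C$^*$-tensor category.

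More generally, let $\cB$ be a rigid C$^*$-2-category with simple units and nonzero hom-categories $\cB_{ij}$. Its center $\cZ(\cB)$ consists of the families $E_i\in\cB_{ii}$ with natural multiplicative isomorphisms $XE_j\to E_iX$ for $X\in\cB_{ij}$. We quote the Morita invariance of the center from \cite{Sch}, and its unitary version from \cite{NY}.

\begin{proposition}\label{morita}
For each $i$, the functor $E\mapsto E_i$ is a braided equivalence $\cZ(\cB)\to\cZ(\cB_{ii})$, and it restricts to an equivalence of the unitary parts. If $\cB_{jk}$ is realized as the category of $Q_j$-$Q_k$-bimodules in $\cB_{ii}$, the inverse sends $E$ to the family $E\ot Q_j$, where $Q_j$ acts on the left through $c^E$.
\end{proposition}

Finally we recall de-equivariantization \cite{Mu00,DY}. Suppose that $\Rep K$ is a subcategory of $\cC$, where $K$ is a compact group. For $X,Y\in\cC$ put
$$B(X,Y)=\bigoplus_{V\in\Irr\Rep K}V^*\ot\Hom(X,VY),\qquad B_X=B(X,X).$$
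These $K$-modules are finite-dimensional, since only the $V\subset X\bar Y$ contribute. They are the morphism spaces of a C$^*$-category on which $K$ acts, and
\begin{equation}\label{deeq}
\Hom(VX,WY)=\big(\Hom_{\mathbb{C}}(V,W)\ot B(X,Y)\big)^K,\qquad V,W\in\Rep K,
\end{equation}
compatibly with composition, adjoints, and tensoring on the left by $\Rep K$.

We call $\Rep K$ \emph{central} if the inclusion is lifted to a braided unitary tensor functor into the unitary part of $\cZ(\cC)$. In that case the $B(X,Y)$ form a tensor category. The maps $a\mapsto a\ot1$ and $a\mapsto1\ot a$ are induced by $T\mapsto T\ot1$ and $T\mapsto(c^V\ot1)(1\ot T)$ on $\Hom(X,VY)$.

\section{HARMONIC COCYCLES}
In this section $\cC$ has a generator $u$. An \emph{ind-object} is a sum $Z=\bigoplus_xH_x\ot x$ with arbitrary Hilbert spaces $H_x$. Then $\End(Z)$ is the von Neumann algebra $\bigoplus_xB(H_x)$, with trace $\Tr=\sum_xd(x)\Tr_{H_x}$. A projection of finite trace cuts out an object of $\cC$.

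Let $Z$ be an ind-object with a unitary half-braiding $c$. On the Hilbert space $\Hom(\one,Z)$ we have the contractions
$$P_X\xi=(\iota\ot\tr_X)\big(c_X(1\ot\xi)\big).$$
By \cite[Sections 3 and 4]{NY}, the ind-object $Z_{\rm reg}=\bigoplus_xx\bar x$ has a unitary half-braiding giving the regular representation of the fusion algebra. That is, $\Hom(\one,Z_{\rm reg})=\ell^2$, the $P_x$ are the convolution operators of Section 2, and $P_u=P$.

\begin{definition}
A cocycle with values in $Z$ is a natural family $b_X:X\to ZX$ such that
\begin{equation}\label{cocycle}
b_{XY}=b_X\ot1+(c_X\ot1)(1\ot b_Y).
\end{equation}
It is harmonic if $(\iota\ot\tr_u)(b_u)=0$. The coboundary of $\xi\in\Hom(\one,Z)$ is the cocycle $(\partial\xi)_X=c_X(1\ot\xi)-\xi\ot1$.
\end{definition}

Put $\|b\|_u^2=\tr_u(b_u^*b_u)$. By (\ref{cocycle}), $\|b_{XY}\|\leq\|b_X\|+\|b_Y\|$, so
\begin{equation}\label{lip}
\|b_x\|\leq n\,d(u)^{1/2}\|b\|_u\qquad\text{for }x\subset u^n .
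\end{equation}
For coboundaries we have
\begin{equation}\label{cob}
(\iota\ot\tr_X)((\partial\xi)_X)=(P_X-1)\xi,\qquad \|\partial\xi\|_u^2=2\,\mathrm{Re}\langle(1-P_u)\xi,\xi\rangle .
\end{equation}
Cocycles with values in $\one$ are the additive gradings. For $Z\in\cC$, identity (\ref{cocycle}) says that $\left(\begin{smallmatrix}c&b\\0&1\end{smallmatrix}\right)$ is a half-braiding on $Z\oplus\one$. So the space $H^1(\cC,Z)$ of cocycles modulo coboundaries is $\Ext^1_{\cZ(\cC)}(\one,Z)$. It is finite-dimensional by (\ref{lip}).

\begin{lemma}\label{hodge}
If $Z\in\cZ(\cC)$ is unitary, each class in $H^1(\cC,Z)$ contains exactly one harmonic cocycle.
\end{lemma}
\begin{proof}
A harmonic coboundary vanishes by (\ref{lip}) and (\ref{cob}). For existence, we must show that $(\iota\ot\tr_u)(b_u)$ lies in the range of $1-P_u$, which is $\ker(1-P_u)^\perp$. If $P_u\xi=\xi$, then $\partial\xi=0$, so $\delta=(\xi^*\ot1)b$ is an additive grading. Since $\delta(\bar x)=-\delta(x)$ and $u\cong\bar u$, we get $\tr_u(\delta_u)=0$, as required.
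\end{proof}

For a harmonic cocycle $b$ with values in an ind-object $Z$, define the covariance
$$\Sigma_n=(\iota\ot\tr_{u^n})(b_{u^n}b_{u^n}^*)\in\End(Z).$$

\begin{lemma}\label{ergodic}
We have $(\iota\ot\tr_{u^n})(b_{u^n})=0$ and $\Tr\Sigma_n=n\|b\|_u^2$. In particular $\sup_x\|b_x\|=\infty$ if $b\neq0$. The operators $\Sigma_n/n$ converge in norm to a positive operator $\Sigma_\infty$ which commutes with the half-braiding and satisfies $\Tr\Sigma_\infty^2<\infty$.
\end{lemma}
\begin{proof}
The first identity follows from (\ref{cocycle}) by induction. Put
$$\Phi(a)=(\iota\ot\tr_u)\big(c_u(1\ot a)c_u^*\big),\qquad a\in\End(Z).$$
This map is unital, completely positive and trace preserving, so it is a contraction on $L^2(\End(Z),\Tr)$. Expand $b_{u\,u^n}$ by (\ref{cocycle}). The cross terms in $\Sigma_{n+1}$ vanish by the first identity, so $\Sigma_{n+1}=\Sigma_1+\Phi(\Sigma_n)$. Hence $\Sigma_n=\sum_{k<n}\Phi^k(\Sigma_1)$, and $\tr_{u^n}(b_{u^n}^*b_{u^n})=\Tr\Sigma_n=n\|b\|_u^2$.

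By the mean ergodic theorem, $\Sigma_n/n$ converges in $L^2$ to a fixed point $\Sigma_\infty$ of $\Phi$. The $L^2$-norm dominates the operator norm. For any fixed point $a\in L^2$,
$$\|c_u(1\ot a)c_u^*-a\ot1\|_2^2=2d(u)\big(\|a\|_2^2-\mathrm{Re}\langle\Phi(a),a\rangle\big)=0 .$$
So $a$ commutes with $c_u$, and hence with every $c_X$.
\end{proof}

The following standard identity takes the place of the invariance of the Haar weight.

\begin{lemma}\label{haar}
Let $A,B$ be ind-objects, and let $f_X\in\Hom(AX,BX)$ be natural in $X\in\cC$ and zero on all but finitely many simple objects. Then
$$\sum_yd(y)(\iota\ot\Tr_y)(f_{uy})=\sum_xd(x)(\iota\ot\Tr_x)(f_x)\ot1_u .$$
\end{lemma}
\begin{proof}
Decompose each $uy$ by isometries $v:x\to uy$, so that $f_{uy}=\sum_v(1\ot v)f_x(1\ot v^*)$. Let $\hat v:\bar y\to\bar xu$ correspond to $v$ by Frobenius reciprocity. The partial trace of the term indexed by $v$ is
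$$(1\ot\bar R_x^*\ot1)(f_x\ot\hat v\hat v^*)(1\ot\bar R_x\ot1).$$
Frobenius reciprocity preserves the trace inner product. So for fixed $x$, the morphisms $(d(y)/d(x))^{1/2}\hat v$ are isometries decomposing $\bar xu$. Thus $\sum_{y,v}d(y)\hat v\hat v^*=d(x)1$.
\end{proof}

The next estimate is an operator form of the entropy argument in \cite{EK,Ozawa}.

\begin{proposition}\label{entropy}
If $D=D(\cC)<\infty$, then every harmonic cocycle satisfies
$$\Sigma_1\leq4D\,d(u)\,\Sigma_\infty .$$
\end{proposition}
\begin{proof}
Fix $n$. For a finitely supported family $F_y\in\Hom(Auy,Buy)$ put
$$I(F)=\sum_yd(y)(\iota\ot\Tr_y)(F_y).$$
Let $\beta_y=b_{uy}$. Let $s_y\in\End(uy)$ be the scalar $h_n(y)$, and let $t_y\in\End(uy)$ act by $h_{n+1}(x)$ on the $x$-isotypic part. By (\ref{cocycle}) and Lemmas \ref{ergodic} and \ref{haar},
$$I(\beta s)=(\iota\ot\tr_{u^n})(b_{u\,u^n})=b_u,\qquad I(\beta t)=(\iota\ot\tr_{u^{n+1}})(b_{u^{n+1}})\ot1_u=0 .$$
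In the same way,
$$(\iota\ot\tr_u)I(\beta s\beta^*)=(\iota\ot\tr_u)I(\beta t\beta^*)=\Sigma_{n+1}.$$
Put $w=s+t$ and $k=(s-t)w^{-1/2}$, with $k=0$ where $w=0$. Then $b_u=I(\beta w^{1/2}k)$. We have $I(FG^*)=\tilde F\tilde G^*$, where $\tilde F$ is the row with entries $d(y)^{1/2}(1\ot\bar R_y^*)(F_y\ot1_{\bar y})$. Therefore $b_ub_u^*\leq\|I(k^2)\|\,I(\beta w\beta^*)$, and so
\begin{equation}\label{cs}
\Sigma_1\leq2\|I(k^2)\|\,\Sigma_{n+1}.
\end{equation}

Let $H_n=-\sum_xd(x)^2h_n(x)\log h_n(x)$. By (\ref{kappa}), $H_{n+1}-H_n$ is the relative entropy of the probability measure $\kappa(x,y)h_n(y)$ with respect to the probability measure $\kappa(x,y)h_{n+1}(x)$. Since $\sum p\log(p/q)\geq\sum(\sqrt p-\sqrt q)^2$ for probability measures, we obtain
\begin{eqnarray*}
\|I(k^2)\|\ \leq\ \Tr_uI(k^2)&=&d(u)\sum_{x,y}\kappa(x,y)\frac{(h_n(y)-h_{n+1}(x))^2}{h_n(y)+h_{n+1}(x)}\\
&\leq&2d(u)\sum_{x,y}\kappa(x,y)\big(h_n(y)^{1/2}-h_{n+1}(x)^{1/2}\big)^2\\
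&\leq&2d(u)(H_{n+1}-H_n).
\end{eqnarray*}
Jensen's inequality gives $H_n\leq\log V(n)$, so $\liminf_n(n+1)(H_{n+1}-H_n)\leq D$. Now let $n\to\infty$ in (\ref{cs}) along a subsequence realizing this lower limit.
\end{proof}

\begin{proposition}\label{exist}
Suppose $\cC$ is infinite and $D(\cC)<\infty$. Then there are simple unitary objects $Z\in\cZ(\cC)$ with $H^1(\cC,Z)\neq0$, and only finitely many up to isomorphism.
\end{proposition}
\begin{proof}
Since $\|h_n\|_2^2\geq1/V(n)$, the operator $P$ on $\ell^2$ has norm one. As $1+P\geq2/d(u)$, its spectrum contains $1$. It has no nonzero fixed vector: by the maximum principle such a vector is constant, and $\cC$ is infinite. So for each $k$ the spectral subspace of $[1-1/k,1]$ contains a vector $\xi_k$ with $\|\partial\xi_k\|_u=1$ in $Z_{\rm reg}$. Then $\|(1-P)\xi_k\|^2\leq1/(2k)$.

Replace each multiplicity space of $Z_{\rm reg}$ by its ultrapower along a free ultrafilter on $\mathbb{N}$. This operation commutes with tensoring by $X\in\cC$, because a given simple object occurs in $Xx$ or $xX$ for only finitely many $x$. We obtain an ind-object with a unitary half-braiding. By (\ref{lip}) and (\ref{cob}), the sequence $\partial\xi_k$ defines a harmonic cocycle $b$ in it with $\|b\|_u=1$.

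By Proposition \ref{entropy}, $\Sigma_\infty\neq0$. Let $p\neq0$ be a spectral projection of $\Sigma_\infty$ for an interval $[\epsilon,\infty)$, $\epsilon>0$. It has finite trace, so it cuts out a unitary object of $\cZ(\cC)$. The cocycle $(p\ot1)b$ is harmonic, and it is nonzero since $p\Sigma_\infty p\neq0$. By Lemma \ref{hodge}, some simple summand has nonzero cohomology.

Now let $Z_1,\dots,Z_r$ be pairwise non-isomorphic simple unitary objects with nonzero cohomology. Choose harmonic cocycles $b_i$ with $\|b_i\|_u^2=d(Z_i)$, and let $b$ be their direct sum. By Schur's lemma and Lemma \ref{ergodic}, $\Sigma_\infty=1$, so $\|\Sigma_1\|\leq4D(\cC)d(u)$. The operator $\Sigma_1$ factors through $u\bar u$. Hence
$$r\leq\sum_id(Z_i)=\Tr\Sigma_1\leq d(u)^2\|\Sigma_1\|\leq4D(\cC)d(u)^3 .$$
\end{proof}

\section{COMPACT GROUPS IN THE CENTER}
We call a unitary object $Z\in\cZ(\cC)$ \emph{Tannakian} if $(c^Z_Z)^2=1$ and $\theta_Z=1$.

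\begin{proposition}\label{symmetric}
A simple unitary object $Z\in\cZ(\cC)$ with $H^1(\cC,Z)\neq0$ is Tannakian.
\end{proposition}
\begin{proof}
Let $0\to Z\to E\to\one\to0$ be a non-split extension in $\cZ(\cC)$. By naturality of the twist, $\theta_E-1$ maps $E$ into $Z$ and restricts to the scalar $\theta_Z-1$ on $Z$. As the extension does not split, $\theta_Z=1$.

The double braiding on $EZ$ induces the identity on the quotient $\one Z$. So $c^E_Zc^Z_E-1$ is a morphism $EZ\to ZZ$ in $\cZ(\cC)$ extending $(c^Z_Z)^2-1$. By duality it gives a morphism $E\to ZZ\bar Z$. If $(c_Z^Z)^2\neq1$, the restriction of this morphism to $Z$ is nonzero. It then has a left inverse, because $Z$ is simple and $ZZ\bar Z$ is semisimple in $\cZ(\cC)$. This would split the extension.
\end{proof}

We will apply this to the kernel $\cN$ of a grading of $\cC$ by a group $U$. To return from $\cN$ to $\cC$ we use the action of $U$ on $\cZ(\cN)$, known for fusion categories from \cite{GNN}. Let $\cB$ be the 2-category with objects $g\in U$ and $\cB_{gh}=\cC_{g^{-1}h}$. An object of $\cZ(\cB)$ is a family $E_g\in\cN$ with isomorphisms $c^g_X:XE_{gh}\to E_gX$ for $X\in\cC_h$. The group $U$ acts on $\cZ(\cB)$ by left translation of the index. By Proposition \ref{morita}, evaluation at $e$ identifies $\cZ(\cB)$ with $\cZ(\cN)$.

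\begin{proposition}\label{extend}
Let $\cC$ be finitely generated with $D(\cC)<\infty$, and graded by $U$ with kernel $\cN$. Let $Z\in\cZ(\cN)$ be simple and unitary with $H^1(\cN,Z)\neq0$. Then the half-braiding of $Z$ extends to a unitary half-braiding on the preimage of a finite index subgroup of $U$.
\end{proposition}
\begin{proof}
Regard $Z$ as an object of $\cZ(\cB)$. All its translates are simple and unitary, with nonzero $\Ext^1(\one,\cdot)$. By Lemma \ref{kernel} and the finiteness in Proposition \ref{exist}, the stabilizer $U_1$ of its isomorphism class has finite index. For $k\in U_1$ choose a unitary isomorphism $\phi_k$, with components $\phi_{k,g}:Z_g\to Z_{kg}$. Then
$$\phi_{k,lg}\phi_{l,g}=\alpha(k,l)\phi_{kl,g}$$
for a 2-cocycle $\alpha$ with values in $\mathbb{T}$.

The $\phi_k$ define a projective representation of $U_1$ on $\Ext^1(\one,Z)$ with multiplier $\alpha^{\pm1}$. Let $r\geq1$ be its dimension. Taking phases of determinants shows that $\alpha^r$ is a coboundary, so we may rescale the $\phi_k$ to get $\alpha^r=1$. The corresponding central extension of $U_1$ by the $r$-th roots of unity is virtually polycyclic, so it has a torsion-free subgroup of finite index. Let $U_2$ be the image of this subgroup in $U_1$. The extension splits over $U_2$, so after rescaling again, $\alpha=1$ on $U_2$. Then
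$$c_X=c^e_X(1\ot\phi_{h,e}),\qquad X\in\cC_h,\ h\in U_2,$$
is the required half-braiding.
\end{proof}

\begin{proposition}\label{tannaka}
Let $Z\in\cZ(\cC)$ be Tannakian.
\begin{itemize}
\item[(1)] There are compact Lie groups $K\subset L$ such that $Z$ generates $\Rep L$ in the unitary part of $\cZ(\cC)$, it generates $\Rep K$ in $\cC$, and the forgetful functor is restriction. For $V\in\Rep L$ and $X\in\Rep K$, the morphism $c^V_X$ is the flip.
\item[(2)] After replacing $\cC$ by ${}_Q\cC_Q$ and $Z$ by $Z\ot Q$, for a suitable Q-system $Q\in\Rep K$, the group $K$ is connected.
\item[(3)] Suppose $K$ is connected. Then $\cC$ has a grading with values in $N_L(K)/K$, trivial on $\Rep K$, with the following property. Let $H$ be a closed group with $K\subset H\subset N_L(K)$, and let $\cC^H$ be the preimage of $H/K$. Then $\Rep L\to\cZ(\cC^H)$ factors through a braided unitary tensor functor $\Rep H\to\cZ(\cC^H)$ which lifts the restriction to $K$.
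\end{itemize}
\end{proposition}
\begin{proof}
$(1)$ The category $\cE$ generated by $Z$ in the unitary center is symmetric with trivial twist. For $V,W\in\cE$, the morphism $c^W_V$ is natural in $V$ for all morphisms of $\cC$. It equals $(c^V_W)^{-1}$, so it is also natural in $W$ for all morphisms of $\cC$. Hence it extends to a unitary symmetry, with trivial twist, on the subcategory of $\cC$ generated by $Z$. By the Doplicher--Roberts theorem \cite{DR}, a category with such a symmetry is $\Rep K$ with the flip, for a compact group $K$. The composite $\cE\to\Rep K\to\Hilb$ is a symmetric fiber functor. So $\cE=\Rep L$ by Tannaka--Krein duality, and $K\subset L$ are closed subgroups of the unitary group of $Z$.

$(2)$ Let $K^0$ be the identity component and $Q=C(K/K^0)$. By Proposition \ref{morita}, $V\in\Rep L$ corresponds to the bimodule $V\ot Q$, on which the left and right actions agree through the flip. Such bimodules in $\Rep K$ are the $K$-equivariant vector bundles on $K/K^0$. They form the symmetric category $\Rep K^0$, and $Z\ot Q$ generates it.

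$(3)$ Fix $x\in\Irr\cC$. For $V\in\Rep L$ and $\xi\in V^K=\Hom_\cC(\one,V)$, put
$$T_\xi=c^V_x(1\ot\xi)\in\Hom(x,Vx)=(V\ot B_x)^K .$$
The algebra $\mathcal{O}(L/K)$ of representative functions is spanned by the functions $f_{\eta,\xi}(gK)=\eta(g\xi)$ with $\eta\in V^*$. Since $T_\xi$ is natural in $V$, the Peter--Weyl theorem gives a $K$-equivariant linear map
$$\pi:\mathcal{O}(L/K)\to B_x,\qquad\pi(f_{\eta,\xi})=(\eta\ot\iota)T_\xi .$$
We have $T_{\xi\ot\xi'}=(1\ot T_{\xi'})T_\xi$ and the domain is commutative, so $\pi$ is a unital homomorphism.

It also preserves adjoints. Indeed, let $f_i$ be the coordinates of $g\xi$ in an orthonormal basis, and put $a_i=\pi(f_i)$, $a_i'=\pi(\bar f_i)$. Unitarity of $c^V$ and $c^{\bar V}$, and multiplicativity of $\pi$, give
$$\sum_ia_i^*a_i=\sum_ia_i'^*a_i'=\sum_ia_i'a_i=\|\xi\|^2 .$$
Applying a faithful trace of $B_x$ to $\sum_i(a_i^*-a_i')^*(a_i^*-a_i')$ gives $a_i'=a_i^*$.

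The image of $\pi$ is thus a finite-dimensional commutative C$^*$-algebra. The connected group $K$ acts trivially on it, so it lies in $B_x^K=\End(x)=\mathbb{C}$. Hence $\pi$ is a $K$-invariant $*$-character, that is, evaluation at a $K$-fixed point $g_xK$ of $L/K$. This means that $g_x\in N_L(K)$ and
\begin{equation}\label{gx}
c^V_x(1\ot\xi)=g_x\xi\ot1,\qquad\xi\in V^K .
\end{equation}
By multiplicativity of the half-braiding, $x\mapsto g_xK$ is a grading. It is trivial on $\Rep K$ by $(1)$.

By (\ref{gx}), an $H$-invariant vector is a morphism in $\cZ(\cC^H)$. By duality, so is every $H$-linear map between representations of $L$. Every representation of $H$ is a summand of a representation of $L$, so the factorization follows.
\end{proof}

Next we show that a cocycle with values in a central $\Rep K$ makes the action of the Lie algebra $\mathfrak{k}$ inner.

\begin{lemma}\label{lie}
Let $K$ be a compact connected Lie group with $\Rep K$ central in $\cC$, and let $b$ be a cocycle with values in $W\in\Rep K$. Regard $b_X\in(W\ot B_X)^K$ as a $K$-linear map $\rho_X:W^*\to B_X$. There is a $K$-linear map $\lambda:W^*\to\mathfrak{k}_{\mathbb{C}}$ such that $\rho_V(\zeta)$ is the action of $\lambda(\zeta)$ on $V$ for all $V\in\Rep K$, and
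\begin{equation}\label{inner}
\lambda(\zeta)\cdot a=\rho_Y(\zeta)a-a\rho_X(\zeta),\qquad a\in B(X,Y).
\end{equation}
If $W$ is irreducible and nontrivial and $b\neq0$, then $\lambda$ is an isomorphism onto $\mathfrak{g}_{\mathbb{C}}$ for a simple ideal $\mathfrak{g}$ of $\mathfrak{k}$.
\end{lemma}
\begin{proof}
The family $\rho_V(\zeta)\in B_V=\End_{\mathbb{C}}(V)$ is natural in $V$ and obeys the Leibniz rule on tensor products. So it is given by an element $\lambda(\zeta)\in\mathfrak{k}_{\mathbb{C}}$.

Let $T=\sum_iv_i\ot a_i\in\Hom(X,VY)$, where $(v_i)$ is a basis of $V$. The identity $b_{VY}T=(1\ot T)b_X$ reads
$$\sum_i\lambda(\zeta)v_i\ot a_i+\sum_iv_i\ot\rho_Y(\zeta)a_i=\sum_iv_i\ot a_i\rho_X(\zeta).$$
Since $T$ is invariant, the first sum equals $-\sum_iv_i\ot\lambda(\zeta)\cdot a_i$. Such $a_i$ span $B(X,Y)$, so (\ref{inner}) follows.

Suppose $W$ is irreducible and nontrivial. If $\lambda=0$, then $\rho_X$ takes values in the center of $B_X$. The connected group $K$ acts trivially there, so $\rho_X=0$ for all $X$. If $\lambda\neq0$, its image is a nontrivial irreducible submodule of $\mathfrak{k}_{\mathbb{C}}$, that is, a complexified simple ideal.
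\end{proof}

\begin{proposition}\label{split}
Let $\cC$ be graded by $U$ with kernel $\cN$. Let $G$ be a compact connected simple Lie group with trivial center such that $\Rep G\subset\cN$ is central in $\cC$. Suppose $\cN$ has a nonzero cocycle $b$ with values in $W=\mathfrak{g}_{\mathbb{C}}^*$. Then $\cC$ is graded by a finite abelian group with kernel equivalent to $\Rep G\boxtimes\cD$, for some subcategory $\cD$.
\end{proposition}
\begin{proof}
We first extend $b$ to $\cC$. Let $\cB$ be the 2-category associated with the grading. The objects $\one,W\in\cZ(\cC)$ give constant families in $\cZ(\cB)$. By Proposition \ref{morita}, the extension defined by $b$ comes from an extension $(E_g)$ of $\one$ by $W$ in $\cZ(\cB)$. Since $\Hom_\cC(\one,W)=0$, each $E_g$ splits uniquely in $\cN$ as $W\oplus\one$. We obtain natural families $b^g_X:X\to WX$ with $b^e|_\cN=b$ and
$$b^g_{XY}=b^g_X\ot1+(c^W_X\ot1)(1\ot b^{gh}_Y),\qquad X\in\cC_h .$$
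By the same proposition and the uniqueness of the splittings, such a system is determined by $b^e|_\cN$.

Let $V\in\Rep G$ and $0\neq X\in\cC_g$. Naturality gives $(1\ot c^V_X)b^e_{XV}=b^e_{VX}c^V_X$. As $b^g_V$ is a morphism of the central subcategory $\Rep G$, the left side is
$$(1\ot c^V_X)(b^e_X\ot1)+c^{WV}_X(1\ot b_V^g)=(1\ot c^V_X)(b^e_X\ot1)+(b^g_V\ot1)c^V_X .$$
By naturality of $c^V$ and $c_V^Wc_W^V=1$, the right side is
$$(b^e_V\ot1)c^V_X+(c^W_V\ot1)c^V_{WX}(b^e_X\ot1)=(b^e_V\ot1)c^V_X+(1\ot c^V_X)(b^e_X\ot1).$$
Hence $b^g_V=b^e_V$. So $(b^g-b^e)|_\cN$ is a cocycle vanishing on $\Rep G$, and it is zero by Lemma \ref{lie}. For each $k\in U$, the system $(b^{kg})_g$ therefore coincides with $(b^g)_g$. Thus $b^g$ does not depend on $g$, and it is a cocycle on $\cC$, which we again call $b$.

By Lemma \ref{lie} and Schur's lemma, we may rescale $b$ so that $\lambda$ is the identity of $\mathfrak{g}_{\mathbb{C}}$. Then (\ref{inner}) and equivariance give
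$$[\rho_X(\zeta),\rho_X(\zeta')]=\zeta\cdot\rho_X(\zeta')=\rho_X([\zeta,\zeta']).$$
So $\rho_X$ integrates to a homomorphism $\sigma_X$ from the universal cover $\tilde G$, which is compact, to the invertible elements of $B_X$. It satisfies $g\cdot\sigma_X(k)=\sigma_X(gkg^{-1})$. The cocycle identity says that $\rho_{XY}=\rho_X\ot1+1\ot\rho_Y$, so $\sigma_{XY}=\sigma_X\ot\sigma_Y$.

For $z$ in the finite center of $\tilde G$, the elements $\sigma_X(z)$ lie in $B_X^G=\End(X)$, and they are natural and multiplicative in $X$. They define a grading of $\cC$ with values in the dual of this center. Let $\cM$ be its kernel.

The objects $Y$ with $b_Y=0$ form a subcategory $\cD$ of $\cM$. Closure under conjugates follows from $b_{Y\bar Y}\bar R_Y=0$. By (\ref{inner}), $G$ acts trivially on $B(Y,Y')$ for $Y,Y'\in\cD$. So (\ref{deeq}) gives
$$\Hom(VY,V'Y')=\Hom_G(V,V')\ot\Hom(Y,Y').$$
Hence $(V,Y)\mapsto VY$ is a fully faithful functor $\Rep G\boxtimes\cD\to\cM$. The half-braiding makes it a unitary tensor functor.

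Finally, let $x\in\Irr\cM$, so that $\sigma_x$ factors through $G$. Choose $V\in\Rep G$ whose conjugate occurs in $\sigma_x$. Then $p=\int_G\sigma_{Vx}(g)\,dg$ is a nonzero idempotent of $B_{Vx}=\End_{\mathbb{C}}(V)\ot B_x$. It is $G$-invariant, so $p\in\End(Vx)$. Since $\rho_{Vx}(\zeta)p=0$ for all $\zeta$, its image $Y$ lies in $\cD$. By Frobenius reciprocity $x\subset\bar VY$. Thus the functor is an equivalence.
\end{proof}

\section{CATEGORIES OF POLYNOMIAL GROWTH}

\begin{lemma}\label{finitekernel}
If $\cC$ has a grading with finite kernel $\cN$, then the invertible objects generate a subcategory of finite index.
\end{lemma}
\begin{proof}
Each $\cC_g$ is an indecomposable left module category over the fusion category $\cN$. For simple $x\in\cC_g$, the algebra $x\bar x$ is the internal endomorphism algebra of $x$. By Ocneanu rigidity \cite{ENO}, a fusion category has finitely many indecomposable semisimple module categories, and each has finitely many simple objects. So the algebras $x\bar x$, $x\in\Irr\cC$, fall into finitely many isomorphism classes.

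If $x\bar x\cong y\bar y=A$ as algebras, then $t=\bar x\ot_Ay$ satisfies $xt\cong y$. Since $d(x)=d(y)$, we get $d(t)=1$, so $t$ is invertible. Thus the group of invertible objects has finitely many orbits on $\Irr\cC$ under right multiplication. By conjugation, the same holds on the left.
\end{proof}

\begin{theorem}\label{gromov}
Let $\cC$ be finitely generated. Then $D(\cC)<\infty$ if and only if $\cC$ has a reduction $\Rep K\boxtimes\Hilb_\Gamma^\omega$, where $K$ is a compact connected Lie group with trivial center and $\Gamma$ is a finitely generated torsion-free nilpotent group. In this case $V(n)\asymp n^D$ with
$$D=\dim K+\sum_{j\geq1}j\,\mathrm{rank}(\Gamma_j/\Gamma_{j+1}),$$
where $\Gamma=\Gamma_1\supset\Gamma_2\supset\cdots$ is the lower central series.
\end{theorem}
\begin{proof}
The category $\Rep K$ has finite index in $\Rep\tilde K$, where $\tilde K$ is the universal cover. So it grows like $n^{\dim K}$ by \cite{BV}. The growth of $\Gamma$ is given in \cite{Bass,Guiv}, and volumes multiply under $\boxtimes$. Hence the ``if'' part and the last assertion follow from Lemma \ref{reduction}.

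We prove the converse by induction on the integer part of $D(\cC)$. Consider all pairs consisting of a reduction $\cM$ of $\cC$ and a grading of $\cM$ by a group $U$. By Lemmas \ref{reduction} and \ref{kernel}, $\ell(U)\leq D(\cC)$. Choose a pair with $\ell(U)$ maximal. Its kernel $\cN$ is finitely generated, and $D(\cN)<\infty$.

Suppose first that $\cN$ is finite. By Lemma \ref{finitekernel}, $\cM$ has a finite index subcategory $\Hilb_\Lambda^\omega$. The group $\Lambda$ is finitely generated with $D<\infty$. So it has a torsion-free nilpotent subgroup $\Gamma$ of finite index, and we are done.

Now suppose that $\cN$ is infinite. By Propositions \ref{exist} and \ref{symmetric}, there is a simple Tannakian object $Z\in\cZ(\cN)$ with $H^1(\cN,Z)\neq0$. By Proposition \ref{extend}, after replacing $U$ by a subgroup of finite index and $\cM$ by its preimage, $Z$ is a Tannakian object of $\cZ(\cM)$.

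Let $K\subset L$ be the groups of Proposition \ref{tannaka}. The Q-system $Q$ in part (2) of that proposition lies in $\cN$. So ${}_Q\cM_Q$ is still graded by $U$, with kernel ${}_Q\cN_Q$, and the cohomology of $Z$ is preserved by Proposition \ref{morita}. We may therefore assume that $K$ is connected. Neither replacement changes $\ell(U)$.

Combining the given grading with that of Proposition \ref{tannaka}(3), we grade $\cM$ by a group $U'\subset U\times N_L(K)/K$. Let $\cN'$ be the kernel. By maximality of $\ell(U)$, the surjection $U'\to U$ has finite kernel. So $\cN'$ has finite index in $\cN$. Moreover $\Rep K$ is a central subcategory of $\cN'$.

Let $b\neq0$ be a harmonic cocycle on $\cN$ with values in $Z$. If $b$ vanished on $\cN'$, then finite index and (\ref{cocycle}) would give $\sup_x\|b_x\|<\infty$, contrary to Lemma \ref{ergodic}. In $\cZ(\cN')$ the object $Z$ is a sum of irreducible representations of $K$. So $\cN'$ has a nonzero cocycle with values in an irreducible $W\in\Rep K$.

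If $W$ were trivial, this cocycle would be an additive grading of $\cN'$. Lemma \ref{enlarge} would then contradict the maximality of $\ell(U)$. So $W$ is nontrivial, and by Lemma \ref{lie} we have $W\cong\mathfrak{g}_{\mathbb{C}}^*$ for a simple ideal $\mathfrak{g}$ of $\mathfrak{k}$.

Let $G$ be the adjoint group of $\mathfrak{g}$, and let $H$ be the product of $K$ and its centralizer in $L$. The compact group $N_L(K)/H$ embeds in the discrete group $\mathrm{Out}(K)$, so it is finite. Hence $\cM^H$ has finite index in $\cM$. It is graded by a subgroup of $U'$, with kernel $\cN'$.

The adjoint action on $\mathfrak{g}$ is a homomorphism $H\to G$ which is already surjective on $K$. By Proposition \ref{tannaka}(3), the functor
$$\Rep G\to\Rep H\to\cZ(\cM^H)$$
makes the subcategory $\Rep G\subset\Rep K\subset\cN'$ central in $\cM^H$, extending its central structure in $\cN'$. Proposition \ref{split} now shows that $\cC$ has a reduction $\Rep G\boxtimes\cD$.

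The category $\cD$ is finitely generated because the product is. Since $\Rep G$ is infinite, it grows at least linearly, so $D(\cD)\leq D(\cC)-1$. In particular this case does not occur when $D(\cC)<1$. By induction, $\cD$ has a reduction $\Rep K'\boxtimes\Hilb_\Gamma^\omega$ of the required form. Then $\Rep(G\times K')\boxtimes\Hilb_\Gamma^\omega$ is a reduction of $\cC$ by Lemma \ref{reduction}.
\end{proof}

\begin{remark}
Morita equivalence cannot be omitted. The category $\Rep O(2)$ has linear growth but only two invertible objects. It is Morita equivalent to the category of Hilbert spaces graded by the infinite dihedral group.
\end{remark}

\begin{corollary}\label{qg}
Let $\mathbb{G}$ be a finitely generated discrete quantum group with left Haar weight $\varphi$. Let $u$ be a generator of the category $\cC$ of finite-dimensional unitary representations of its compact dual, and let $p_n\in L^\infty(\mathbb{G})$ be the central projection given by the simple subobjects of $u^n$. Suppose $\varphi(p_n)\leq n^k$ for some $k$ and infinitely many $n$. Then $\cC$ is as in Theorem \ref{gromov}, and $\varphi(p_n)\asymp n^D$ for an integer $D$.

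The Hopf algebra of a compact matrix quantum group of Kac type has integer or infinite Gelfand--Kirillov dimension.
\end{corollary}
\begin{proof}
With the usual normalization, the minimal central projection indexed by $x$ has Haar weight $d(x)^2$, so $\varphi(p_n)=V(n)$. In the Kac case $d(x)=\dim x$. Then $V(n)$ is also the dimension of the span of the products of at most $n$ matrix coefficients of $u$.
\end{proof}

The same arguments give a reconstruction theorem in all Lie types. For type $A$, the categories with the given fusion rules were classified by Kazhdan and Wenzl \cite{KW}.

\begin{corollary}
Let $K_0$ be a compact connected Lie group with trivial center. A category $\cC$ with the same fusion rules and dimensions as $\Rep K_0$ is equivalent to $\Rep K_0$.
\end{corollary}
\begin{proof}
Each subcategory of $\cC$ has the fusion rules of a quotient of $K_0$, which is again connected with trivial center. So $\cC$ has no nontrivial finite subcategory. It also has no nontrivial grading, since by Tannaka duality a character of the abelian grading group gives a central element of $K_0$.

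Suppose $K_0$ is nontrivial, and apply Propositions \ref{exist}, \ref{symmetric} and \ref{tannaka} to $\cC$. The group $K$ is connected because $\Rep(K/K^0)$ is finite. As all gradings are trivial, $\Rep K$ is central in $\cC$ and $Z$ is a nontrivial irreducible representation of $K$. Lemma \ref{lie} and Proposition \ref{split} give $\cC\simeq\Rep G\boxtimes\cD$. By induction on $\dim K_0$, we get $\cC\simeq\Rep K_1$ for a compact connected group $K_1$. A compact connected group is determined by its fusion rules \cite{McM}, so $K_1\cong K_0$.
\end{proof}

\section{NEAR EQUALITY IN YOUNG'S INEQUALITY}
It remains to compare $V(n)$ with
$$a_n=\|h_n\|_2^2=h_{2n}(\one)=\frac{\dim\End(u^n)}{d(u)^{2n}} .$$
The arguments are the ones known for groups \cite{VSC,CSC}.

\begin{proposition}\label{nash}
Let $D>0$. If $V(r)\geq cr^D$ for some $c>0$ and all $r\geq1$, then $a_n=O(n^{-D/2})$. If $V(r)\asymp r^D$, then $a_n\asymp n^{-D/2}$.
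\end{proposition}
\begin{proof}
Below, $c'$ and $C$ denote positive constants independent of $n$ and $r$. Put $\cE(f)=\langle(1-P)f,f\rangle$. Applying (\ref{lip}) and (\ref{cob}) in $Z_{\rm reg}$, we get
$$\|f-P_xf\|_2\leq r\,(2d(u)\cE(f))^{1/2},\qquad x\subset u^r .$$
Average over $x$ with weights $d(x)^2/V(r)$. The average of the $P_x$ is convolution by a function of $\ell^2$-norm $V(r)^{-1/2}$. So (\ref{Y}) gives
$$\|f\|_2\leq r\,(2d(u)\cE(f))^{1/2}+V(r)^{-1/2}\|f\|_1 .$$
Since $a_n-a_{n+1}=\langle(1-P^2)h_n,h_n\rangle\geq2\cE(h_n)/d(u)$, we obtain
$$a_n^{1/2}\leq r\,d(u)(a_n-a_{n+1})^{1/2}+V(r)^{-1/2}.$$
Taking $r=\lceil(4/(ca_n))^{1/D}\rceil$ yields $a_n-a_{n+1}\geq c'a_n^{1+2/D}$. The increments of $a_n^{-2/D}$ are then bounded below, so $a_n=O(n^{-D/2})$.

Now suppose $V(r)\asymp r^D$. Let $l(x)$ be the least $m\geq0$ with $x\subset u^m$, and put $f=\max(2r-l,0)$. Then $\|f\|_2^2\geq r^2V(r)$, $\|f\|_1\leq2rV(2r)$, and
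$$\cE(f)=\tfrac12\sum_{x,y}\kappa(x,y)(f(x)-f(y))^2\leq V(2r)\leq Cr^{-2}\|f\|_2^2 .$$
For $r=\lceil\sqrt n\,\rceil$ and large $n$, Jensen's inequality for the spectral measure of $f$ gives
$$\|h_n*f\|_2^2\geq(1-Cr^{-2})^{2n}\|f\|_2^2\geq c'\|f\|_2^2 .$$
By (\ref{Y}), $a_n\geq c'\|f\|_2^2/\|f\|_1^2\geq c'V(r)/(4V(2r)^2)$, which is of order $n^{-D/2}$.
\end{proof}

\begin{theorem}\label{young}
Let $\cC$ be finitely generated. Then $D(\cC)<\infty$ if and only if there is $c>0$ such that
$$\|h_n*h_n\|_2\geq c\|h_n\|_1\|h_n\|_2\qquad\text{for all }n.$$
In this case $\|h_n\|_2^2\asymp n^{-D(\cC)/2}$.
\end{theorem}
\begin{proof}
The displayed inequality says that $a_{2n}\geq c^2a_n$. Suppose $D=D(\cC)<\infty$. If $D=0$, then $\cC$ is finite by Theorem \ref{gromov}, and $1/V(n)\leq a_n\leq1$. If $D>0$, then Theorem \ref{gromov} and Proposition \ref{nash} apply. In both cases $a_n\asymp n^{-D/2}$, and the inequality follows.

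If $D(\cC)=\infty$, Proposition \ref{nash} shows that $a_n$ decays faster than every power of $n$. This is incompatible with $a_{2^k}\geq c^{2k}a_1$.
\end{proof}

In particular, $V(n)\asymp n^D$ if and only if $h_{2n}(\one)\asymp n^{-D/2}$. This is the relation between growth and random walks considered in \cite{BV}. We also obtain the analogue of Varopoulos' description of recurrent groups.

\begin{corollary}
The random walk defined by a generator is recurrent, that is, $\sum_nh_n(\one)=\infty$, if and only if $\cC$ has a reduction $\Hilb_{\mathbb{Z}^r}$ with $r\leq2$.
\end{corollary}
\begin{proof}
Since $h_{2n+1}(\one)\leq h_{2n}(\one)=a_n$, recurrence means that $\sum_na_n=\infty$. By Proposition \ref{nash} and Theorem \ref{young}, this holds exactly when $D(\cC)\leq2$. In Theorem \ref{gromov}, this forces $K$ to be trivial and $\Gamma=\mathbb{Z}^r$ with $r\leq2$. For these groups $H^3(\Gamma,\mathbb{T})=0$.
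\end{proof}

\begin{question}
The dual of $SU_q(2)$ has polynomial growth if volumes are measured with classical dimensions. Is every discrete quantum group with this weaker property built from nilpotent groups and $q$-deformations of compact Lie groups?
\end{question}

\end{document}
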